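# The Navier-slip thin-film equation for 3D droplets: regularity and uniqueness of weak solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the thin-film equation $\partial_t h+\nabla\cdot(h^2\nabla\Delta h)=0$ with zero contact angle on a two- or three-dimensional substrate. We prove that a weak solution which is locally close to a traveling wave, and has dry substrate ahead of it, is classical and has a $C^{1,\alpha}$ contact line. We deduce that every non-degenerate droplet, of arbitrary size and shape, generates a classical solution. This solution is the only weak solution with its initial data for as long as it remains classical. The proofs rest on the Lyapunov functional $\int h^{1/3}|\nabla h|^2$, whose dissipation is a sum of squares vanishing on all planar traveling waves.

## 1. The setting

### 1.1. Formulation as a free-boundary problem

Let $d\in\{2,3\}$, the physical case being $d=2$. The height $h(t,x)\ge0$ of a viscous film with Navier slip obeys
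$$\partial_th+\nabla\cdot(hu)=0,\qquad u:=h\nabla\Delta h,\qquad\text{in }\{h>0\}\subseteq\mathbb R\times\mathbb R^d.\tag{1.1}$$
In complete wetting, $h$ and $\nabla h$ vanish on the contact line $\partial\{h>0\}$, which moves with velocity $u$.

### 1.2. Weak solutions to the thin-film equation

Weak solutions were constructed in one dimension by Bernis and Friedman [3], Beretta, Bertsch, and Dal Passo [1], and Bertozzi and Pugh [4]. In higher dimensions they are due to Dal Passo, Garcke, and Grün [7] and Grün [19]. Finite speed of propagation and waiting times are treated by Grün [18] and De Nitti and Fischer [9], and Hölder continuity for $d=2$ by Cornalba, Fischer, and Maringová Kokavcová [6].

The question whether the zero contact angle selects a unique solution goes back to [1]. Taranets and Chugunova [27] recently proved uniqueness in one dimension, under structural conditions on both solutions near their contact points. For (1.1) with $d\ge2$ we know of no result on uniqueness among weak solutions with a moving contact line, nor on the regularity of their contact lines. Gnann and Petrache [15, §1.3] single out these two gaps.

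### 1.3. Well-posedness and classical solutions

Small perturbations of a traveling wave were treated in one dimension by Giacomelli, Gnann, Knüpfer, and Otto [13], Gnann [14], and Gnann and Wisse [16]. Gnann and Petrache [15] treated $d=2$. For linear mobility in higher dimensions see John [20] and Seis [25], and for partial wetting see Degtyarev [10]. In these works uniqueness holds within the function space of the construction.

### 1.4. Link to the porous-medium equation

For the porous-medium equation, well-posedness for non-degenerate data is due to Daskalopoulos and Hamilton [8] and Koch [23]. Kienzler, Koch, and Vázquez [22] showed that flat weak solutions are regular. We prove counterparts of these results for (1.1), where no comparison principle is available.

Our substitute is a functional of the form $\int h^a|\nabla h|^2$. In one dimension such functionals were introduced by Laugesen [24], and studied further by Jüngel and Matthes [21] and Chugunova and Taranets [5]. To our knowledge, the multi-dimensional identity below is new, as is its use to measure the distance from a traveling wave.

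### 1.5. Traveling waves and the linearized evolution

Put $g:=h^{2/3}$ and, on $\{g>0\}$,
$$s:=\nabla g,\qquad M:=g\nabla^2g,\qquad m:=g\Delta g,\qquad J:=g^2\nabla\Delta g.$$
Then (1.1) becomes
$$\partial_tg+u\cdot s+\tfrac23g\,\nabla\cdot u=0,\qquad u=\tfrac32U,\qquad U:=J+\tfrac12ms+Ms-\tfrac14|s|^2s.\tag{1.2}$$
It is invariant under rigid motions and under the scalings
$$g\mapsto A^{-1}g(\rho^4A^{-3}t,\rho x),\qquad A,\rho>0.\tag{1.3}$$

A *wave* of slope $\xi\in\mathbb R^d$ is a function $\ell=\ell_\xi+\text{const}$, where $\ell_\xi:=\xi\cdot x+\frac38|\xi|^4t$. Its positive part $g=\ell_+$ is a solution with velocity $u_\xi:=-\frac38|\xi|^2\xi$. The linearization of (1.2) in $\{\ell>0\}$ is
$$\partial_tv+u_\xi\cdot\nabla v+\xi\cdot\bar w+\tfrac23\ell\,\nabla\cdot\bar w=0,\tag{1.4}$$
where
$$\bar w:=\tfrac32\left(\ell^2\nabla\Delta v+\tfrac12\ell\xi\Delta v+\ell\,\nabla^2v\,\xi-\tfrac14|\xi|^2\nabla v-\tfrac12(\xi\cdot\nabla v)\xi\right).$$
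For $\xi=0$ this reads $\partial_tv+\ell^3\Delta^2v=0$. For $\xi=e_d$, write $x=(y,x_d)$, $z:=\ell$, and $D_z:=z\partial_z$. In the variables $(t,y,z)$ we obtain the operator of [15]:
$$z\partial_tv+\mathcal Lv=0,\qquad \mathcal L:=q(D_z)+2z^2(D_z+1)(D_z+\tfrac12)\Delta_y+z^4\Delta_y^2.\tag{1.5}$$
The polynomial $q(\lambda)=\lambda^4-\lambda^3-\lambda^2-\lambda/8$ has the roots $-\frac12,\ \frac12-\beta,\ 0,\ 1+\beta$, where $\beta:=(\sqrt{13}-1)/4\approx0.65$.

## 2. Main results and outline

### 2.1. Weak solutions and regular points

**Definition 2.1.** Let $O\subseteq\mathbb R^d$ be open. A function $h\ge0$ is a *weak solution* on $[t_0,t_1)\times O$ if:

1. $h\in C([t_0,t_1);L^1_{\rm loc}(O))$ and $g\in L^6_{\rm loc}([t_0,t_1);W^{1,6}_{\rm loc}(O))$.
2. For almost every $t$ we have $h(t)\in H^3_{\rm loc}(\{h(t)>0\})$. The functions $u$ and $|\nabla h||\nabla^2h|$, extended by zero, lie in $L^2_{\rm loc}([t_0,t_1)\times O)$.
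3. $\partial_th+\nabla\cdot(hu)=0$ in the sense of distributions.

For the *Cauchy problem* we take $t_0=0$ and $O=\mathbb R^d$. We then also require, for each $T<t_1$, that $h\in L^\infty(0,T;L^1)$ and that $|\nabla g|^6+|u|^2+|\nabla h|^2|\nabla^2h|^2$ be integrable over $(0,T)\times\mathbb R^d$.

No energy or entropy inequality is assumed. Grün [19] proved that for every compactly supported $0\le h_0\in H^1(\mathbb R^d)$ the Cauchy problem has such a solution with $t_1=\infty$ (see also [9, §2]).

**Definition 2.2.** A space-time point is *regular* if in some neighborhood one of the following holds:

- $h$ vanishes.
- $h$ is smooth and positive.
- For some $\alpha>0$, the set $\{h>0\}$ is a $C^{1,\alpha}$ domain in which $h$ is smooth, and $g$ is $C^{1,\alpha}$ in $(t,x)$ up to its boundary, where $g=0$ and $\nabla g\ne0$.

A function $h_0\ge 0$ is a *regular droplet* if, for some $\alpha>0$, the set $\Omega_0:=\{h_0>0\}$ is open and bounded with $C^{1,\alpha}$ boundary, $g_0:=h_0^{2/3}\in C^{1,\alpha}(\overline\Omega_0)$, and $g_0=0$, $\nabla g_0\neq0$ on $\partial\Omega_0$.

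### 2.2. Main results

**Theorem 2.3 (Well-posedness and weak–strong uniqueness).** Let $h_0$ be a regular droplet and let $h$ be any global weak solution of the Cauchy problem with data $h_0$. Let $T_*$ be the supremum of all $T$ such that every point of $(0,T)\times\mathbb R^d$ is regular. Then $T_*>0$. Every weak solution of the Cauchy problem with data $h_0$ coincides with $h$ for $t<T_*$.

The main step is a local statement. Put $Q_r:=[-4r,4r)\times B_r$.

**Theorem 2.4 (Flatness implies regularity).** For every $\alpha\in(0,\beta)$ there is $\varepsilon_0>0$ with the following property. Let $h$ be a weak solution on $Q_1$ with
$$h(-4,\cdot)=0\quad\text{on }B_1,\qquad\big\|h^{2/3}-(x_d+\tfrac38t)_+\big\|_{L^{13/2}(Q_1)}\le\varepsilon_0.$$
Then every point of $(-\frac18,\frac18)\times B_{1/8}$ is regular with exponent $\alpha$. In this cylinder $\{h>0\}=\{x_d>Z_0(t,y)\}$ with $Z_0\in C^{1,\alpha}$. The velocity $u$ extends continuously to the contact line, where it equals $-\frac38|\nabla g|^2\nabla g$, and the contact line moves with it.

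No monotonicity, gradient bound, or connectedness of $\{h>0\}$ is assumed. The threshold $\beta$ is the singular exponent in the expansions of [13–15].

**Corollary 2.5 (Stability under rough perturbations).** Let $h$ be as in Theorem 2.3 and let $0<T_1<T_2<T_*$. Let $h_k$ be global weak solutions of the Cauchy problem. Assume that $h_k(0)$ is bounded in $H^1$, converges to $h_0$ in $L^1$, and is supported in $\Omega_0+B_{1/k}$. Then $h_k\to h$ in $C([0,T_2];L^1)$. For large $k$, every point of $[T_1,T_2]\times\mathbb R^d$ is regular for $h_k$.

These results rest on the following identity.

**Theorem 2.6 (A Lyapunov functional).** Set $\mathcal F(h):=\frac12\int h|\nabla g|^2=\frac29\int h^{1/3}|\nabla h|^2$ and
$$\mathcal D:=\big|J+\tfrac34ms+\tfrac54Ms\big|^2+\tfrac3{80}|ms+Ms|^2+\tfrac15|Ms|^2+\tfrac3{20}|s|^2|M|^2.$$
Every weak solution of the Cauchy problem with $\mathcal F(h(0))<\infty$ satisfies
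$$\mathcal F(h(t))+\int_0^t\!\!\int g^{1/2}\mathcal D=\mathcal F(h(0))\qquad\text{for all }t.$$

We make no claim about uniqueness after a singularity, such as the collision of two droplets.

### 2.3. Outline

Since $h\nabla g$ is a gradient, $\frac12\int h|\nabla g-\xi|^2$ differs from $\mathcal F$ by a multiple of the conserved mass. Thus $\mathcal F$ controls the distance to waves of every slope. In §4.1–4.2 we localize this fact to a Caccioppoli inequality, valid for all weak solutions.

In §4.3–4.4 we combine it with the linear theory of §3 in a blow-up argument, of the kind used in partial regularity theory (cf. Evans [12]). This proves Theorem 2.4. In §4.5 we show that every weak solution starting from a regular droplet is regular for a short time, and then compare two such solutions.

### 2.4. Notation

We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$. Integrals involving $s,M,J,u$ extend over $\{g>0\}$. For $|\xi|\le2$ we put
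$$\sigma:=s-\xi,\qquad w:=u-u_\xi,\qquad\omega:=\frac{|\sigma|^2}{|\sigma|^2+|\xi|^2},\qquad X_\xi:=|J|^2+|s|^2|M|^2+|s|^6\omega,$$
with $\omega:=1$ if $\xi=0$. Definition 2.1 gives $X_0\in L^1_{\rm loc}$. It also gives $g\in L^{15/2}_{\rm loc}$, because $g\in L^6_tL^\infty_x$ and $h\in L^\infty_tL^1_x$ locally. Distinguishing $|s|\le4$ from $|s|>4$, we find
$$|u|\lesssim X_\xi^{1/2}+|s|,\qquad|w|+\big||s|^2s-|\xi|^2\xi\big|\lesssim X_\xi^{1/2}+|\sigma|,\qquad\min\{|s|^4,|s|^6\}|\sigma|^2\lesssim X_\xi.\tag{2.1}$$

## 3. Linear theory

In this section $\nabla=\nabla_{y,z}$.

### 3.1. Coercivity

The first lemma is the basic weak estimate of [15, §3.2.1], for one choice of weight.

**Lemma 3.1.** For $v\in C_c^\infty(\{z>0\})$,
$$\int z^{-9/10}v\,\mathcal Lv\gtrsim\int z^{-9/10}\left(v^2+z^2|\nabla v|^2+z^4|\nabla^2v|^2\right).$$

*Proof.* Fourier transform in $y$, with dual variable $\eta$, and put $f:=z^{1/20}\hat v$. With norms in $L^2(dz/z)$, the left-hand side is the $\eta$-integral of
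$$\|D_z^2f\|^2+0.835\|D_zf\|^2+q(-\tfrac1{20})\|f\|^2+2\|D_z(z|\eta|f)\|^2-0.055\|z|\eta|f\|^2+\|z^2|\eta|^2f\|^2.$$
The negative term is absorbed, since $\|z|\eta|f\|^2\le\|f\|\,\|z^2|\eta|^2f\|$ and $0.055^2<0.015<4q(-\frac1{20})$. ∎

**Lemma 3.2.** There is $\delta_*>0$ with the following property. Let $v$ be smooth for $t$ in an open interval, $|y|<r$, and $0<z<r\le1$. Assume that $v_j:=z^j|\nabla^jv|\in L^2(z^{-9/10}dy\,dz\,dt)$ locally in time, for $j\le4$. Suppose
$$z\partial_tv+\mathcal Lv=\sum_{j=0}^4a_j:z^j\nabla^jv,$$
where $|a_4|\le\delta_*$ and, for some function $\Lambda(t)\ge1$,
$$z^i|\nabla^ia_j|\le\delta_*+(z\Lambda)^{(4-j+i)/4}\qquad\text{for }0\le i\le(j-2)_+.$$
Then for every smooth cut-off $0\le\zeta(y,z)\le1$, compactly supported in $\{|y|<r,\ 0\le z<r\}$,
$$\frac d{dt}\int\zeta^4z^{1/10}v^2+c\int\zeta^4z^{-9/10}v^2\le C_\zeta\Lambda(t)\int_{\operatorname{supp}\zeta}z^{1/10}v^2.\tag{3.1}$$

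*Proof.* Put $d\mu:=\zeta^4z^{-9/10}dy\,dz$ and $K:=(z\Lambda)^{1/4}/\zeta\ge z/\zeta$. Test the equation with $\zeta^4z^{-9/10}v$, and integrate by parts until no factor $v$ carries more than two derivatives. No terms arise at $z=0$: insert a cut-off $\chi(z/\epsilon)$, whose $D_z$-derivatives are bounded, and use dominated convergence.

Lemma 3.1, applied to $\zeta^2v$, now gives
$$\frac12\frac d{dt}\int zv^2d\mu+c\sum_{j\le2}\int v_j^2d\mu\le\sum_{i,j\le2}\int\Big(C\delta_*+C_\zeta\sum_{1\le n\le4-i-j}K^n\Big)v_iv_j\,d\mu.$$
For small $\delta_*$, Young's inequality reduces the right-hand side to $C_\zeta\int(K^2v_1^2+K^4v_0^2)\,d\mu$. Another integration by parts yields
$$\int K^2v_1^2d\mu\le C_\zeta\int K^2v_0\big(v_2+(1+K)v_1\big)d\mu.$$
After absorption only $\int K^4v_0^2d\mu$ remains, which gives (3.1). ∎

### 3.2. Regularity at the free boundary

Let $\Pi_r:=\{|t|<r,\ |y|<r,\ 0<z<r\}$.

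**Proposition 3.3.** Let $v$ be a smooth solution of (1.5) in $\Pi_1$ with $\int_{\Pi_1}z^{1/2}|\nabla v|^2\le1$. Then there is $\bar\xi\in\mathbb R^d$ with $|\bar\xi|\lesssim1$ and
$$|\nabla v-\bar\xi|\lesssim(|t|+|y|+z)^\beta\qquad\text{in }\Pi_{1/2}.$$

*Proof.* Write $N_r(f):=\int_{\Pi_r}z^{-9/10}f^2$. Radii $r'<r$ below lie in $(\frac12,1]$.

*Step 1: Tangential derivatives.* After subtracting a constant, $v$ is bounded in $L^2(\Pi_1\cap\{z>\frac12\})$. Here we use Poincaré's inequality in space and the equation for the time derivative of a weighted mean. Since $z^{-1/2}$ is integrable, $\sup_z|v|$ is bounded in $L^2_{t,y}$. Hence $N_1(v)\lesssim1$.

On cubes of side comparable to $z$, equation (1.5) is uniformly parabolic after dilation. So every solution $f$ satisfies
$$N_{r'}\big(z^{j}\nabla_{t,y,z}^jf\big)\lesssim_j N_r(f).\tag{3.2}$$
Let $\delta_\lambda$ denote a difference of small step $\lambda>0$ in $t$ or in some $y_i$. Apply (3.1) to $\delta_\lambda f$, with a cut-off in time. Split the right-hand side at $z=\lambda$, and use (3.2) where $z>\lambda$. This gives $N_{r'}(\delta_\lambda f)\lesssim\lambda N_r(f)$.

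By iteration $N_{r'}(\delta_\lambda^nv)\lesssim_n\lambda^n$ for every $n$. By the characterization of Besov spaces through higher differences, all $(t,y)$-derivatives of $v$ have bounded $N_{r'}$. They solve (1.5). Hence (3.2) and the Sobolev embedding in $(t,y,\log z)$ give
$$|\nabla_{t,y}^iD_z^jv|\lesssim_{i,j}z^{-1/20}.$$

*Step 2: The normal direction.* Read (1.5) as an Euler equation for $q(D_z)v$. Its right-hand side is $O(z^{19/20})$, together with all $D_z$- and tangential derivatives. The homogeneous solutions $z^{-1/2}$ and $z^{1/2-\beta}$ are excluded, since $\frac12-\beta<-\frac1{20}$. Thus $v=b_0(t,y)+O(z^{19/20})$.

Inserting this gives $q(D_z)v=-z\partial_tb_0+O(z^{39/20})$, and therefore
$$v=b_0+b_1z+b_2z^{1+\beta}+O(z^{39/20}).$$
The $b_i(t,y)$ are smooth with universal bounds, and the expansion may be differentiated by $D_z$ and $\nabla_{t,y}$. The claim follows. ∎

## 4. Nonlinear theory

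### 4.1. The structure of the nonlinearity

For $\tau\in[0,\frac12]$ put $\mu:=\tau(1+2\tau)/4$ and
$$V_\tau:=U+\tau(ms+Ms)+\mu|s|^2s.$$
As we shall see, the functional $\frac12\int g^{1+\tau}|s|^2$ is dissipated at the rate $\int g^\tau U\cdot V_\tau$. Following the systematic integration by parts of [21], we add the divergences
$$\begin{aligned}
N_0&:=g^{-\tau}\nabla\cdot(g^{1+\tau}|s|^4s)=(1+\tau)|s|^6+4|s|^2s\cdot Ms+|s|^4m,\\
N_1&:=g^{-\tau}\nabla\cdot(g^{1+\tau}|s|^2Ms)=|s|^2s\cdot J+(2+\tau)|s|^2s\cdot Ms+2|Ms|^2+|s|^2|M|^2,\\
N_2&:=g^{-\tau}\nabla\cdot(g^{1+\tau}|s|^2ms)=|s|^2s\cdot J+(2+\tau)|s|^4m+|ms+Ms|^2-|Ms|^2.
\end{aligned}$$

**Lemma 4.1.** There are smooth functions $c_0,c_1,c_2$ of $\tau\in[0,\frac12]$ such that
$$U\cdot V_\tau+c_0N_0+c_1N_1+c_2N_2\gtrsim X_0.\tag{4.1}$$
Moreover, let $V:=V_{1/2}=J+ms+\frac32Ms$ and $S:=g^{3/2}(\frac35M+\frac25m\,\mathrm{Id})$. Then for every $\xi$,
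$$\tfrac23g^{1/2}w\cdot V=g^{1/2}\mathcal D-\tfrac14\nabla\cdot\big(S(|s|^2s-|\xi|^2\xi)\big).\tag{4.2}$$

*Proof.* For $\lambda>0$ let $R:=\frac\tau2(ms+Ms)+(\lambda+\frac\mu2)|s|^2s$. Then
$$U\cdot V_\tau=|U+R|^2-2\lambda|s|^2s\cdot U-|R|^2.$$
Choose
$$c_0:=\frac{\tau\mu-\lambda}5,\qquad c_2:=\frac{(1+\tau)\lambda+\tau\mu/2-c_0}{2+\tau},\qquad c_1:=2\lambda-c_2.$$
Outside the first square, the terms $|s|^2s\cdot J$, $|s|^4m$, and $|s|^2s\cdot Ms$ then cancel. The left-hand side of (4.1) equals
$$|U+R|^2+\big(c_2-\tfrac{\tau^2}4\big)|ms+Ms|^2+(2c_1-c_2)|Ms|^2+c_1|s|^2|M|^2+c_3|s|^6,\tag{4.3}$$
where $c_3:=\frac\lambda2-(\lambda+\frac\mu2)^2+(1+\tau)c_0$.

First take $\lambda=\frac1{10}$. Then $c_2=(0.12+0.1\tau+0.3\tau\mu)/(2+\tau)$ lies in $(\tau^2/4,\,0.11)$. Since $\mu\le\tau/2$,
$$c_3=\frac{1-\tau}{50}-\frac{\mu(8-11\tau-6\tau^2)}{80}\ge\frac1{100}-\frac{\tau(8-11\tau)}{160}\ge\frac1{100}-\frac1{110}.$$
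All coefficients in (4.3) are positive, and (4.1) follows.

Next take $\tau=\frac12$ and $\lambda=\frac18$. Then $c_0=c_3=0$, $c_1=\frac3{20}$, $c_2=\frac1{10}$, and (4.3) equals $\mathcal D$. This is (4.2) for $\xi=0$. The general case follows from $\nabla\cdot S=g^{1/2}V$ and $\frac23w=U+\frac14|\xi|^2\xi$. ∎

For $\tau=0$, estimate (4.1) recovers inequalities of Bernis [2] and Grün [17].

### 4.2. Nonlinear estimates

Let $h$ be a weak solution on $[t_0,t_1)\times O$. Let $0\le\zeta\le1$ be a smooth cut-off, compactly supported in $x$, with $|\nabla^j\zeta|\lesssim\varrho^{-j}$ for $j\le2$. Put
$$\varphi:=\zeta^6,\qquad\gamma:=\frac g{\varrho\zeta},\qquad\text{so that}\qquad g^j|\nabla^j\varphi|\lesssim\varphi\gamma^j.$$
Unless $\zeta$ vanishes near $t_0$, we assume that the densities being estimated are locally integrable at time $t_0$. A *weight* is a smooth function $a(g)>0$ with $|ga'|+|g^2a''|\lesssim a\lesssim g+g^{3/2}$. The following rules are proved in Appendix B.

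**Lemma 4.2.** Let $a$ be a weight.

(i) For almost every $t$, we have $\int\nabla\cdot Y=0$ for every $Y\in W^{1,1}_{\rm loc}(\{g(t)>0\})$ that has compact support in $O$ and satisfies $\nabla\cdot Y,\ |Y||s|/g\in L^1$.

(ii) For $0<\nu\le2$ and almost every $t$,
$$\int\varphi\frac ag\gamma^\nu|M|^2\lesssim\int\varphi\frac ag\Big(\gamma^\nu|\sigma|(|J|+|s||M|)+\gamma^{\nu+2}|\sigma|^2\Big).\tag{4.4}$$

(iii) If $\Gamma'\in C_c^\infty((0,\infty))$ or $\Gamma(h)=h^{5/3}$, then
$$\partial_t\Gamma(h)=-\nabla\cdot(\Gamma'(h)hu)+\Gamma''(h)hu\cdot\nabla h.$$

(iv) If $\frac agX_0\in L^1_{\rm loc}$, then $\int\varphi a|s|^2$ is absolutely continuous in time, and
$$\frac d{dt}\frac12\int\varphi a|s|^2=\frac12\int\partial_t\varphi\,a|s|^2-\int hU\cdot\nabla\Big(g^{-3/2}\big[\varphi(am+\tfrac12ga'|s|^2)+ag\,s\cdot\nabla\varphi\big]\Big).\tag{4.5}$$

**Lemma 4.3.** For $a=g$ and for $a=g^{3/2}$,
$$\sup_t\int\varphi a|s|^2+\iint\varphi\frac ag\big(X_0+\gamma^2|M|^2\big)\lesssim\int\varphi a|s|^2\Big|_{t_0}+\iint_{\operatorname{supp}\zeta}\frac ag\big(\varrho^{-6}g^6+|\partial_t\zeta|^{3/2}g^{3/2}\big).\tag{4.6}$$

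*Proof.* First let $a$ be a weight with $a/g$ bounded and $ga'/a=1+\tau(g)$. Assume $0\le\tau\le\frac12$ and $|g\tau'|\le\delta$, for a small universal $\delta$. The last integral in (4.5) equals
$$\int\varphi\frac ag\,U\cdot\Big(V_\tau+\tfrac12g\tau'|s|^2s+O\big(\gamma|M|+\gamma|s|^2+\gamma^2|s|\big)\Big).$$
Add the integral of the divergence of $\varphi a|s|^2(c_0|s|^2s+c_1Ms+c_2ms)$, which vanishes by Lemma 4.2(i). The derivatives of $c_i(\tau(g))$ contribute $O(\delta X_0)$. By (4.1) and Young's inequality, the result is at least
$$\int\varphi\frac ag\big(cX_0-C\gamma^2|M|^2-C\gamma^6\big).$$
Estimate (4.4), with $\nu=2$ and $\xi=0$, bounds the middle term by a small multiple of the first plus a multiple of the last. The term with $\partial_t\varphi$ is handled by Young's inequality. This proves (4.6) for such weights, in particular for $a=g$.

For $a=g^{3/2}$, choose such weights $a_n\le g^{3/2}$ with $a_n=g^{3/2}$ on $(0,n]$ and $\tau=0$ for large $g$. The constants do not depend on $n$, so Fatou's lemma applies. ∎

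In particular, (4.5) holds for $a=g^{3/2}$. For a vector field $\psi$ define
$$\mathcal A\psi:=\tfrac23\nabla(g\nabla\cdot\psi)+\sum_is_i\nabla\psi_i.$$
Since $hs$ is a gradient, $h\mathcal A\psi$ is a divergence. So $u$ may be replaced by $w$ in $\int hu\cdot\mathcal A\psi$. Using $hs=\frac25\nabla h^{5/3}$, Lemma 4.2(iii) gives, for smooth compactly supported $\psi$,
$$\frac d{dt}\int h\sigma\cdot\psi=\int h\sigma\cdot(\partial_t+u\cdot\nabla)\psi-\int hw\cdot\mathcal A\psi.\tag{4.7}$$

Let $e:=\frac12h|\sigma|^2$. The variational derivative of $\int\varphi e$ with respect to $h$ is
$$\varphi\big(\tfrac12|\sigma|^2-s\cdot\sigma\big)-\tfrac23g\nabla\cdot(\varphi\sigma),$$
and its gradient is $\frac12|\sigma|^2\nabla\varphi-\mathcal A(\varphi\sigma)$. After expanding $|\sigma|^2$, the corresponding chain rule is Lemma 4.2(iii)–(iv). Since $\mathcal A\sigma=\frac23V/g$, identity (4.2) yields
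$$\begin{aligned}\frac d{dt}\int\varphi e+\int\varphi g^{1/2}\mathcal D={}&\int e(\partial_t\varphi+u\cdot\nabla\varphi)-\int hw\cdot\big(\mathcal A(\varphi\sigma)-\varphi\mathcal A\sigma\big)\\&-\frac14\int\nabla\varphi\cdot S(|s|^2s-|\xi|^2\xi).\end{aligned}\tag{4.8}$$
Here $h|\mathcal A(\varphi\sigma)-\varphi\mathcal A\sigma|\lesssim\varphi g^{1/2}(\gamma|M|+\gamma|s||\sigma|+\gamma^2|\sigma|)$.

*Proof of Theorem 2.6.* The Gagliardo–Nirenberg inequality
$$\int g^{6+9/d}\lesssim\Big(\int h\Big)^{6/d}\int|s|^6\tag{4.9}$$
shows that $g\in L^{13/2}((0,T)\times\mathbb R^d)$. Take $\xi=0$ and time-independent cut-offs $\zeta\to1$, with $\varrho\to\infty$. By (4.6), $g^{1/2}X_0$ is integrable. Since $\iint\varphi g^{1/2}\gamma^6\to0$, Hölder's inequality and (4.4) show that the right-hand side of (4.8) tends to zero in $L^1(0,T)$. ∎

The central estimate is the following.

**Proposition 4.4 (Caccioppoli inequality).** Let $W(g):=g^{17/10}+g^{9/2}$, $|\xi|\le2$, and $\varrho\sim1$. Then
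$$\sup_t\int\varphi h|\sigma|^2+\iint\varphi\big(g^{1/2}X_\xi+h|M|^2\big)\lesssim\int\varphi h|\sigma|^2\Big|_{t_0}+\iint_{\operatorname{supp}\zeta}\big(W(g)+|\partial_t\zeta|h\big)|\sigma|^2.\tag{4.10}$$

It is essential that $\frac{17}{10}>\frac32$. This gain will prevent thin layers of liquid from carrying a fixed fraction of the right-hand side.

*Proof.* Write $X=X_\xi$ and $\langle f\rangle:=\int\varphi g^{1/2}f$. Call a term *admissible* if, for every $\delta>0$, it is bounded by
$$\delta\langle X\rangle+C_\delta\big\langle(\gamma^{6/5}+\gamma^4)|\sigma|^2\big\rangle.$$
We record four admissible terms.

- $\langle\gamma^\nu|M|^2\rangle$ for $\frac23\le\nu\le2$, by (4.4).
- $\langle\gamma|\sigma||M|\rangle$, since $\gamma|\sigma||M|\le\gamma^{2/3}|M|^2+\gamma^{4/3}|\sigma|^2$.
- $\langle(\gamma|s|+\gamma^2|s|^2)|\sigma|^2\rangle$, by Young's inequality and the last bound in (2.1).
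- $\langle\gamma|s|^5\omega\rangle$, since $\gamma|s|^5\le\delta|s|^6+C_\delta\gamma^4|s|^2$ and $|s|^2\omega\le2|\sigma|^2$.

Apart from the term with $\partial_t\varphi$, (2.1) bounds the right-hand side of (4.8) by
$$C\Big\langle(X^{1/2}+|\sigma|)\big(\gamma|M|+\gamma|s||\sigma|+\gamma^2|\sigma|\big)+\gamma|\sigma|X^{1/2}\Big\rangle.$$
By Young's inequality and the list above, this is admissible.

On the left-hand side, $\mathcal D\gtrsim|J|^2+|s|^2|M|^2$. To recover the last term of $X$, apply Lemma 4.2(i) to $Y=\varphi g^{3/2}|s|^4\omega s$. Since $|s||\partial_s\omega|\lesssim\omega^{1/2}$,
$$\langle|s|^6\omega\rangle\lesssim\big\langle|s||M|\cdot|s|^3\omega^{1/2}+\gamma|s|^5\omega\big\rangle.$$
Hence $\langle X\rangle\lesssim\langle\mathcal D\rangle$ up to an admissible term. Finally, $\int\varphi h|M|^2\lesssim\langle\gamma|M|^2\rangle$ is admissible. Integration in time gives (4.10). ∎

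Next we derive finite speed of propagation, by an iteration in the spirit of [18, 9]. Let $h$ be a weak solution on $[0,T)\times B_r$, where $\frac12\le r-\varrho<r\le1$. Put
$$Y:=\int_0^T\!\!\int_{B_r}g^{13/2},\qquad I:=\int_{B_r}h(1+|s|^2)\Big|_{t=0}.$$
Use (4.6) and the embedding $W^{1,6}\subset L^\infty$ for $g^{13/12}$. In the mass balance write $h|u|=g^{5/4}\cdot g^{1/4}|u|$. This gives
$$\begin{aligned}
A_1&:=\int_0^T\|g\|_{L^\infty(B_{r-\varrho})}^{13/2}\lesssim I+\varrho^{-6}Y,\\
A_2&:=\sup_t\int_{B_{r-\varrho}}h\lesssim I+\varrho^{-1}T^{4/13}Y^{5/26}(I+\varrho^{-6}Y)^{1/2},\\
\int_0^T\!\!\int_{B_{r-\varrho}}g^{13/2}&\le T^{3/13}A_1^{10/13}A_2.
\end{aligned}\tag{4.11}$$

**Lemma 4.5.** Let $h$ be a weak solution on $[0,T)\times B_r$ with $h(0)=0$. If $\iint g^{13/2}\le\varepsilon(T,r)$, then $h=0$ on $[0,T)\times B_{r/2}$.

*Proof.* By (1.3) we may take $r=1$. Let $Y_j$ be the integral over the ball of radius $\frac12+2^{-j-1}$. Then (4.11) gives $Y_{j+1}\lesssim_T2^{9j}Y_j^{19/13}$. Hence $Y_j\to0$ if $Y_0$ is small. ∎

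### 4.3. Linearization

**Lemma 4.6.** Let $h_k$ be weak solutions on an open cylinder, and let $g_k\to\ell_+$ in $L^{13/2}$ for a wave $\ell$. Then $g_k^\nu|\nabla g_k-\nabla\ell|^2\to0$ in $L^1_{\rm loc}$ for $\frac32\le\nu\le\frac92$.

*Proof.* We drop the index $k$. By (4.6), $g^{1/2}|s|^6+g^{5/2}|M|^2$ is bounded in $L^1_{\rm loc}$. So the set $\{g<\delta\}$ contributes $O(\delta)$. The set $\{g>1/\delta\}$ contributes at most $C(\iint_{\{g>1/\delta\}}g^{13/2})^{2/3}$, which is uniformly small.

For $\chi\in C_c^\infty((0,\infty))$ we have
$$\iint\varphi\chi(g)|\sigma|^2=-\iint(g-\ell)\,\nabla\cdot(\varphi\chi(g)\sigma).$$
The divergence is bounded in $L^2$, and $(g-\ell)\mathbf 1_{\{g\in\operatorname{supp}\chi\}}\to0$ in $L^2$. So this integral tends to zero. ∎

**Lemma 4.7.** Let $h_k$ be weak solutions on a bounded cylinder $Q=[t_0,t_1)\times B_r$. Let $\xi_k\to\xi$, $|\xi_k|\le2$, $\sigma_k:=\nabla g_k-\xi_k$, and $0<\varepsilon_k\to0$. Assume
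$$\iint_Qg_k^{13/2}\lesssim1,\qquad\sup_t\int_{B_r}h_k|\sigma_k|^2+\iint_Q\big(g_k^{1/2}X_{\xi_k}+h_k|M_k|^2\big)\lesssim\varepsilon_k^2.\tag{4.12}$$
Then the following hold along a subsequence.

(i) There is a wave $\ell$ of slope $\xi$ with $g_k\to\ell_+$ in $L^{13/2}(t_0,t_1;C(\overline B_r))$. Moreover $h_k(t)\to\ell_+(t)^{3/2}$ in distributions, for every $t$.

(ii) There is a smooth solution $v$ of (1.4) in the interior of $Q\cap\{\ell>0\}$ with
$$\iint(\ell^{3/2}+|\xi|^4\ell^{1/2})|\nabla v|^2\lesssim1.$$

(iii) For every compact $Q'$ in the interior of $Q$, every $\bar\xi\in\mathbb R^d$, and $\frac32<\nu\le\frac92$,
$$\varepsilon_k^{-2}\iint_{Q'}g_k^\nu|\sigma_k-\varepsilon_k\bar\xi|^2\to\iint_{Q'}\ell_+^\nu|\nabla v-\bar\xi|^2.$$
If $\ell>0$ on $Q'$, this also holds for $\nu=\frac32$.

*Proof. Step 1: The wave.* The functions $g_k^{13/12}$ are bounded in $L^6W^{1,6}$, so $h_k$ is bounded in $L^{13/3}W^{1,6}$. The fluxes $h_ku_k=g_k^{5/4}\cdot g_k^{1/4}u_k$ are bounded in $L^{13/9}$. By the Aubin–Lions–Simon lemma [26, Corollary 4], $h_k\to h$ in $L^{13/3}(t_0,t_1;C(\overline B_r))$. The maps $t\mapsto\int\psi h_k$ are equicontinuous for test functions $\psi$.

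By (4.12) and (2.1), $h_k\sigma_k\to0$ and $h_kw_k\to0$ in $L^1$. The first fact gives $\nabla g=\xi$ on $\{g>0\}$. As $g(t)$ is continuous and $B_r$ is convex, $g(t)=(\xi\cdot x+b(t))_+$. The second fact gives $\partial_th+u_\xi\cdot\nabla h=0$. This proves (i).

*Step 2: Strong convergence.* Choose $\delta_k\to0$ so slowly that the set of *good times*
$$G_k:=\{t:\|g_k(t)-\ell_+(t)\|_\infty\le\delta_k\}$$
has complement of measure tending to zero. Then
$$\int_{G_k^c}\big(1+\|g_k\|_\infty^{9/2}\big)\,dt\to0.\tag{4.13}$$
Locally in $\{\ell>0\}$, the fields $\tilde\sigma_k:=\varepsilon_k^{-1}\mathbf 1_{G_k}\sigma_k$ are gradients, bounded in $L^\infty L^2\cap L^2H^1\subset L^{10/3}$. Let $\nabla v$ be their weak limit.

By (2.1), (4.12), and the Cauchy–Schwarz inequality,
$$\iint h_k|w_k|f\lesssim\varepsilon_k\Big(\iint(g_k^{3/2}+g_k^{5/2})f^2\Big)^{1/2}.$$
Taking $f=|\sigma_k|$ gives $\iint h_k|w_k||\sigma_k|\lesssim\varepsilon_k^2$. Taking $f=1+g_k$ shows that $\varepsilon_k^{-1}h_k|w_k|(1+g_k)$ is bounded in $L^1$. By (4.13), its integral over the bad times tends to zero. The same holds for $\varepsilon_k^{-1}h_k|\sigma_k|$.

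Thus (4.7) bounds the time derivative of $\varepsilon_k^{-1}h_k\sigma_k$ in $L^1W^{-2,1}$. The spatial mollifications of this field are therefore precompact in $L^1_{\rm loc}$. Locally in $\{\ell>0\}$ the field differs from $\ell^{3/2}\tilde\sigma_k$ by $o(1)$ in $L^1$. Together with the $L^2H^1$ and $L^{10/3}$ bounds, this gives $\tilde\sigma_k\to\nabla v$ strongly in $L^2_{\rm loc}(\{\ell>0\})$.

*Step 3: The equation.* At good times, the terms of $w_k$ that are nonlinear in $\sigma_k$ are $O(\varepsilon_k^2)$ in $L^1_{\rm loc}(\{\ell>0\})$. So $\varepsilon_k^{-1}\mathbf 1_{G_k}w_k\rightharpoonup\bar w$ in $L^2_{\rm loc}(\{\ell>0\})$.

Divide (4.7) by $\varepsilon_k$ and pass to the limit. The result is the gradient of (1.4). After adding a function of $t$, the function $v$ solves (1.4), and it is smooth by parabolic regularity. The bound in (ii) follows from (4.12) and Fatou's lemma.

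*Step 4: No concentration.* In (iii), the bad times contribute $o(1)$, by (4.13) and the supremum bound in (4.12). At good times we have $g_k\le2\delta$ on $\{\ell<\delta\}$ for large $k$, so this set contributes $O(\delta^{\nu-3/2})$. On $\{\ell\ge\delta\}$ we use Step 2. ∎

### 4.4. Regularity of flat solutions

We begin away from the contact line.

**Proposition 4.8.** Let $h_k$ be weak solutions in a neighborhood $\mathcal N$ of a point $p$. Suppose $g_k\to\ell_+$ in $L^{13/2}(\mathcal N)$, where $\ell$ is a wave with $\ell(p)>0$. Then, in a fixed neighborhood of $p$ and for large $k$, the function $g_k$ is smooth and $\frac12\ell(p)\le g_k\le2\ell(p)$. There, for all $\xi$ and $j\ge0$, and uniformly in $k$,
$$|\nabla^j(\nabla g_k-\xi)|^2\lesssim_j\iint_{\mathcal N}W(g_k)|\nabla g_k-\xi|^2.$$

*Proof. Step 1: Decay.* Let $P_r:=(-r^4,r^4)\times B_r$. For a weak solution on $P_1$, let $\bar h$ be the mean of $h$ over $P_{1/2}$, and put
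$$\hat E(h):=\iint_{P_1}(g^{3/2}+g^{9/2})|s|^2.$$
We claim that there are $\theta<\frac12$ and $\varepsilon_1>0$ such that, for $\varepsilon\le\varepsilon_1$, the conditions
$$|P_1|^{-1}\iint_{P_1}h^{13/3}\le3^{13/3},\qquad\bar h\in[\tfrac12,2],\qquad\hat E(h)\le\varepsilon^2\tag{4.14}$$
imply that $h(\theta^4t,\theta x)$ satisfies the first condition and has $\hat E\le\theta\varepsilon^2$.

Suppose this fails along a sequence $\varepsilon_k\to0$. By Proposition 4.4 with $\xi=0$, Lemma 4.7 applies on $P_{3/4}$. The limit of $h_k$ is a constant in $[\frac12,2]$, so the first condition is reproduced. The function $v$ solves $\partial_tv+\ell^3\Delta^2v=0$, whence $|\nabla v|\lesssim1$ on $P_{1/2}$. By Lemma 4.7(iii), the new value of $\hat E$ is at most $C\theta^2\varepsilon_k^2$ for large $k$, with $C$ universal. This is a contradiction if $C\theta<1$.

*Step 2: Hölder continuity.* Under (4.14), Poincaré's inequality, the equation, and (4.10) give
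$$\iint_{P_{1/2}}|h-\bar h|\lesssim\iint_{P_{1/2}}(|\nabla h|+h|u|)\lesssim\varepsilon^{1/3}.$$
So the changes of $\bar h$ are summable, and Step 1 can be iterated if $|\bar h-1|$ and $\varepsilon$ are small.

Rescale $g_k$ around points near $p$ by (1.3), with $A=\ell(p)$ and a small fixed $\rho$. By Lemma 4.6, the iteration can start for large $k$. Campanato's criterion then shows that $h_k$ is uniformly Hölder continuous near $p$, with the stated upper and lower bounds.

*Step 3: Smoothness.* For a constant $0<c\le\inf h^2$, the field $f:=\nabla h\in L^2H^2$ solves the strongly parabolic system
$$\partial_tf+c\Delta^2f+\nabla\nabla\cdot\big((h^2-c)\nabla\nabla\cdot f\big)=0.$$
For such divergence-form systems with Hölder coefficients, $\nabla^2f$ is Hölder continuous in the interior (see, e.g., [11]). Differentiating and repeating gives uniform bounds on all derivatives.

Finally, the gradient of (1.2) is a linear system
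$$\partial_t\sigma+g^3\Delta^2\sigma=\sum_{j=1}^3b_j\nabla^j\sigma$$
with uniformly smooth coefficients. Its interior estimates give the last claim. ∎

For a space-time point $p$ put $g_{p,r}:=r^{-1}g(p+r\,\cdot)$, and define the *excess*
$$E(g,\xi):=\iint_{Q_1}W(g)|\nabla g-\xi|^2.$$
Fix $\delta_0>0$ with the following property. If $|\xi-e_d|\le\frac1{100}$ and $\ell$ is a wave of slope $\xi$ with $\|\ell_+-(\ell_\xi)_+\|_{L^{13/2}(Q_{1/2})}\le\delta_0$, then $\ell(0,be_d)=0$ for some $|b|\le\frac1{16}$.

We call a weak solution on $Q_1$ *$(\xi,\varepsilon)$-flat* if
$$g(-4,\cdot)=0,\qquad\|g-(\ell_\xi)_+\|_{L^{13/2}(Q_1)}\le\delta_0,\qquad E(g,\xi)\le\varepsilon^2.$$

**Lemma 4.9 (Improvement of flatness).** For $\alpha\in(0,\beta)$ there are $\theta\in(0,\frac18)$, $\varepsilon_1>0$, and $C_1$ with the following property. Let $g$ be $(\xi,\varepsilon)$-flat, with $|\xi-e_d|\le\frac1{100}$ and $0<\varepsilon\le\varepsilon_1$. Then there are $p=(0,be_d)$ with $|b|\le\frac1{16}$, and $\xi'$ with $|\xi'-\xi|\le C_1\varepsilon$, such that:

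(i) $g_{p,\theta}$ is $(\xi',\theta^\alpha\varepsilon)$-flat.

(ii) For $\theta/4\le\lambda\le\frac12$, the function $g$ vanishes near $p-\lambda e_d$ and is smooth near $p+\lambda e_d$. At the latter point, $C_1^{-1}\le g\le C_1$ and $|\nabla^j(\nabla g-\xi)|\le C_1\varepsilon$ for $j\le7$.

*Proof.* The number $\theta$ is fixed below. Suppose the claim fails for $g_k$, with $\varepsilon_k\to0$, $\xi_k\to\xi$, and $C_1=k$.

Since $g_k(-4)=0$, we may use (4.10) with a time-independent cut-off and no initial term. This gives (4.12) on $[-4,4)\times B_{3/4}$ with universal constants. Let $\ell$ and $v$ be given by Lemma 4.7, and let $p=(0,be_d)$ be the zero of $\ell$.

After a rotation and a scaling, Proposition 3.3 applies to $v$ at $p$. Let $\bar\xi$ be the limit of $\nabla v$ at $p$, and put $\xi_k':=\xi_k+\varepsilon_k\bar\xi$. Lemma 4.7(iii) gives, for small $\theta$,
$$\lim_{k\to\infty}\varepsilon_k^{-2}E\big((g_k)_{p,\theta},\xi_k'\big)=\theta^{-d-1}\iint_{p+Q_\theta}W(\ell_+/\theta)|\nabla v-\bar\xi|^2\le C_0\theta^{2\beta}.$$
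Here $C_0$ is universal. We fix $\theta$ with $C_0\theta^{2\beta}<\theta^{2\alpha}$.

The $L^{13/2}$ condition at the new scale follows from Lemma 4.7(i). The wave $\ell$ increases in time. It is negative on the closed bottom of $p+Q_\theta$ and at the points $p-\lambda e_d$. By Lemma 4.5, applied from time $-4$ on small balls, $g_k$ vanishes near these compact sets for large $k$. Proposition 4.8 gives the rest of (ii). So the claim holds for large $k$, a contradiction. ∎

*Proof of Theorem 2.4.* Fix $|t|,|y|<\frac18$, and put $p_0:=(t,y,-\frac38t)$ and $r_n:=\frac12\theta^n$. Given $\varepsilon>0$, Lemmata 4.5 and 4.6 show that $g_{p_0,r_0}$ is $(e_d,\varepsilon)$-flat if $\varepsilon_0$ is small, uniformly in $(t,y)$.

Iterate Lemma 4.9, starting with $\xi_0=e_d$. We obtain points $p_n$ on the line $\{(t,y)\}\times\mathbb R$ and slopes $\xi_n$ with
$$|p_{n+1}-p_n|\le r_n/16,\qquad|\xi_{n+1}-\xi_n|\lesssim\varepsilon r_n^\alpha.$$
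For small $\varepsilon$ all $\xi_n$ stay within $\frac1{100}$ of $e_d$. Define $Z_0$ by $(t,y,Z_0(t,y)):=\lim p_n$.

The segments $p_{n+1}\pm[r_{n+1}/4,\,r_n/2]e_d$ overlap for consecutive $n$. They cover all points of the line with $|x_d|\le\frac18$ and $x_d\ne Z_0$. Thus $g$ vanishes near each point below $Z_0$, and is smooth and positive near each point above. At the latter points $g\sim x_d-Z_0$, and
$$|\nabla g-\xi_0|\lesssim\varepsilon,\qquad|\nabla^jg|\lesssim\varepsilon g^{1+\alpha-j}\quad(2\le j\le8).\tag{4.15}$$

By (1.2), it follows that $\partial_tg=\frac38|\nabla g|^4+O(\varepsilon g^\alpha)$ and $|\nabla_{t,x}^2g|\lesssim\varepsilon g^{\alpha-1}$. Define $Z$ by $g(t,y,Z(t,y,z))=z$. Then $|\nabla_{t,y,z}^2Z|\lesssim\varepsilon z^{\alpha-1}$. To compare $\nabla_{t,y,z}Z$ at two points at distance $r$, move both by $r$ in the $z$-direction. This shows that $Z\in C^{1,\alpha}$ up to $z=0$, where $Z=Z_0$.

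Hence $g\in C^{1,\alpha}$ up to the contact line. The statements about the velocity follow from (1.2) and (4.15). ∎

**Remark 4.10.** After decreasing $\varepsilon_0$, the same proof gives (4.15) for any $\xi_0$ and $\varepsilon$ with $|\xi_0-e_d|\le\varepsilon_0$ and $E(g,\xi_0)\le\varepsilon^2\le\varepsilon_0^2$.

### 4.5. Well-posedness, uniqueness, and stability

Let $h$ be any weak solution of the Cauchy problem whose datum $h_0$ is a regular droplet. We may assume $\alpha<\beta$ and, by (1.3), $|\nabla g_0|\le1$. Constants may now depend on $h$. For $x_0\in\overline\Omega_0$ and $0<\rho\le1$ put
$$A:=g_0(x_0)+\rho,\qquad g^\rho(t,x):=A^{-1}g(\rho^4A^{-3}t,\,x_0+\rho x),\qquad\xi^\rho:=\rho A^{-1}\nabla g_0(x_0).$$

**Lemma 4.11.** There is $\vartheta\in(0,\frac1{10})$ such that $g^\rho$ and $\xi^\rho$ satisfy (4.12) on $[0,\vartheta)\times B_{1/2}$ with $\varepsilon=\rho^{1+\alpha}/A$, uniformly in $x_0$ and $\rho$.

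*Proof.* Define
$$Y(\rho):=\int_0^\vartheta\!\!\int_{B_1}(g^\rho)^{13/2},\qquad H(\rho):=\frac{A^2}{\rho^2}\sup_{t<\vartheta}\int_{B_1}h^\rho|\nabla g^\rho-\xi^\rho|^2.$$
For small $\vartheta$ and $\rho\in[\frac12,1]$ we have $Y(\rho)\le1$, by absolute continuity of the integral. Also $H(\rho)\lesssim1$ for these $\rho$, by (4.6).

The rescaled data $g^\rho(0)$ and their gradients are uniformly bounded on $B_1$. Halving $\rho$ changes $A$ by a bounded factor, and it decreases the time scale $\rho^4A^{-3}$ by a bounded factor.

Assume $Y(\rho)\le1$. Then (4.11) gives $Y(\rho/2)\le C\vartheta^{3/13}$, and
$$\int_0^\vartheta\big\|W(g^\rho)/h^\rho\big\|_{L^\infty(B_{3/4})}\,dt\le C\vartheta^{7/13}.$$
Estimate (4.10), with a time-independent cut-off, therefore yields
$$H(\rho/2)\le C\rho^{2\alpha}+C\vartheta^{7/13}H(\rho).$$
These constants $C$ do not depend on $\vartheta$. For small $\vartheta$, induction gives $Y(\rho)\le1$ and $H(\rho)\lesssim\rho^{2\alpha}$ for all $\rho$. One more application of (4.10) proves the lemma. ∎

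**Proposition 4.12.** There are $T_0,C>0$ such that every point with $0<t\le T_0$ is regular. If $h(t,x)>0$ at such a point, and $x_0$ is a point of $\overline\Omega_0$ nearest to $x$, then
$$|x-x_0|\le Ct,\qquad|\nabla g-\nabla g_0(x_0)|\le Ct^{\alpha/4},\qquad|\nabla^jg|\le C\rho_*^{1+\alpha-j}\quad(2\le j\le4),\tag{4.16}$$
where $\rho_*:=\min\{g,(tg^3)^{1/4}\}$.

*Proof.* Suppose the claim fails at points $(t_k,x_k)$, with $t_k\to0$ and $C=k$. By Lemma 4.5, $\operatorname{dist}(x_k,\Omega_0)\to0$. Dropping the index, let $\rho$ be the smallest number with
$$|x-x_0|\le\rho/4\qquad\text{and}\qquad t\le\tfrac\vartheta2\rho^4A^{-3}.$$
Then $\rho\to0$. Along a subsequence, $g_0(x_0)/A\to b\in[0,1]$ and $\xi^\rho\to\xi$, and the rescaled points converge to a point $p$. If $b<1$, then $x_0$ approaches $\partial\Omega_0$, and so $\xi\ne0$.

The data $g^\rho(0)$ converge uniformly to $(b+\xi\cdot x)_+\not\equiv0$. They eventually vanish on each compact subset of $\{b+\xi\cdot x<0\}$. By Lemmata 4.11 and 4.7(i), $g^\rho\to\ell_+$ with $\ell=\ell_\xi+b$. By Lemma 4.5, $g^\rho$ eventually vanishes on each compact subset of $\{\ell<0\}$ in $[0,\vartheta)\times B_{1/2}$. So $\ell(p)<0$ is impossible.

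If $|x-x_0|=\rho/4$ infinitely often, then $b=0$ and the spatial part of $p$ is $-\xi/(4|\xi|)$. This would give $\ell(p)<0$. Hence $t=\frac\vartheta2\rho^4A^{-3}$ for large $k$. In particular $\rho\lesssim t^{1/4}$. Also $|x-x_0|\lesssim t$, since $A=\rho$ whenever $x\neq x_0$. Two cases remain.

*Case $\ell(p)>0$.* Proposition 4.8 applies. At $(t,x)$ it gives regularity, $g\sim A$, and $\rho_*\sim\rho$, as well as
$$|\nabla^{j-1}(\nabla g-\nabla g_0(x_0))|\lesssim\rho^{1+\alpha-j}\qquad(j\ge1).$$

*Case $\ell(p)=0$.* Then $\xi\ne0$ and $A\sim\rho\sim t$. After a fixed rotation and scaling around $p$, Theorem 2.4 and Remark 4.10 apply with $\varepsilon\lesssim\rho^\alpha$. At $(t,x)$ we have $g\lesssim t$, so $\rho_*\sim g$, and (4.15) turns into (4.16).

In both cases the claim holds for large $k$, a contradiction. ∎

*Proof of Theorem 2.3.* **Existence.** Proposition 4.12 gives $T_*>0$.

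**Uniqueness for short times.** Let $\tilde h$ be a second weak solution with data $h_0$. It also satisfies Proposition 4.12. Both $g$ and $\tilde g$ are uniformly Lipschitz in $x$, so they converge uniformly to $g_0$ as $t\to0$. As in the one-dimensional argument of [27], we compare them at equal heights near the contact line and at equal positions elsewhere. Put $\Lambda(t):=Ct^{\alpha/4-1}$.

Near a point $x_*\in\partial\Omega_0$, rotate and scale so that $\nabla g_0(x_*)=e_d$. By (4.16), for small times the von Mises transforms $Z,\tilde Z$ are defined on a common small set $\{|y|<r,\ 0<z<r\}$. By Appendix A, $v:=Z-\tilde Z$ satisfies the hypotheses of Lemma 3.2, and hence (3.1).

On a compact subset of $\Omega_0$, both $g$ and $\tilde g$ are bounded below. By (1.2) and (4.16), $v:=g-\tilde g$ solves
$$\partial_tv+g^3\Delta^2v=\sum_{j\le3}a_j:\nabla^jv.$$
Here $|\nabla^ia_j|\lesssim\Lambda^{(4-j+i)/4}$ for $i\le(j-2)_+$, and $|\nabla^ig^3|\lesssim\Lambda^{i/4}$ for $i\le2$. The proof of Lemma 3.2, without the weights in $z$, gives
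$$\frac d{dt}\int\zeta^4v^2\lesssim\Lambda\int_{\operatorname{supp}\zeta}v^2.$$

Let $\Sigma(t),\tilde\Sigma(t)\subset\mathbb R^d_x\times\mathbb R_z$ be the graphs of $g(t),\tilde g(t)$ over their positivity sets, and put
$$\mathcal I(t):=\int_{\Sigma(t)}z^{1/10}\operatorname{dist}(\cdot,\tilde\Sigma(t))^2\,d\mathcal H^d.$$
Choose finitely many charts of the two kinds, with cut-offs such that the sets $\{\zeta=1\}$ cover $\Sigma(t)$ for small $t$. In each chart the two surfaces are uniformly close Lipschitz graphs. So on $\operatorname{supp}\zeta$ the distance is comparable to $|v|$.

Summing over the charts, and using $\mathcal I(0+)=0$, we obtain
$$\mathcal I(t)\lesssim\int_0^t\Lambda(t')\mathcal I(t')\,dt'.$$
Since $\Lambda$ is integrable, Grönwall's lemma gives $\mathcal I=0$. Thus $\Sigma(t)=\tilde\Sigma(t)$ in every chart, and $h=\tilde h$ for short times.

**Continuation.** By Lemma 4.5, the support of $h(t)$ is bounded. So $h(t)$ is a regular droplet for each $t<T_*$. The set of times up to which $h$ and $\tilde h$ agree is closed, by continuity in $L^1_{\rm loc}$. Restarting the preceding argument shows that it is relatively open in $[0,T_*)$. ∎

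*Proof of Corollary 2.5.* Mass is conserved. By (4.6) with $a=g$ and $\varrho\to\infty$, the $h_k$ are bounded in $L^\infty H^1$, and their integrals $\iint X_0$ are bounded. By the Aubin–Lions–Simon lemma, a subsequence converges in $C_tL^1_{\rm loc}\cap L^4_tC_{\rm loc}$.

For $\Gamma'\in C_c^\infty((0,\infty))$, the functions $\Gamma(h_k)$ are bounded in $L^2H^3_{\rm loc}$. This identifies the weak limits of $u_k$ and $\nabla h_k\otimes\nabla^2h_k$ on the positivity set of the limit. So the limit is a weak solution, and it equals $h$ by Theorem 2.3. Conservation of mass upgrades the convergence to $C([0,T_2];L^1)$. By (4.9), $g_k\to g$ in $L^{13/2}((0,T)\times\mathbb R^d)$ for every $T<T_*$.

The support of $h(t)$ increases, since $\partial_tg=\frac38|\nabla g|^4>0$ on the contact line. By Lemma 4.5, for large $k$ the function $h_k$ therefore vanishes outside any given neighborhood of the support of $h$, up to time $T$.

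Near a contact point with $t>0$, a small-scale rescaling of $h$ satisfies the hypotheses of Theorem 2.4 with $\varepsilon_0/2$. The closed bottom of the cylinder lies outside the support of $h$. Hence Theorem 2.4 applies to $h_k$ for large $k$.

Near a point where $h>0$, the proofs of Lemma 4.6 and Proposition 4.8 apply with the smooth function $g$ in place of $\ell$. A covering argument concludes the proof. ∎

## Appendix A. Coordinate transformations

By (1.2), $\partial_tg$ is a sum of products of factors $g^{j-1}\nabla^jg$ whose orders $j$ add up to $4$. Define $Z$ by $g(t,y,Z(t,y,z))=z$, as in [15]. Put $Z_j:=z^{j-1}\nabla_{y,z}^jZ$, and assign to $Z_j$ the degree $j-1$. The chain rule gives
$$\partial_tZ=\Phi(Z_1,Z_2,Z_3,Z_4).$$
Here $\Phi$ is a polynomial of degree at most $3$ in $Z_2,Z_3,Z_4$, in this grading. Its coefficients are smooth in $Z_1$ near $e_d$.

The wave corresponds to $Z=z-\frac38t$, and a perturbation $v$ of $g$ corresponds to $-v$ at first order. So the linearization of $\Phi$ at $(e_d,0,0,0)$ is $-z^{-1}\mathcal L$. For two solutions, the difference $v=Z-\tilde Z$ therefore solves the equation of Lemma 3.2, with $a_0=0$ and
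$$a_j=\int_0^1\partial_{Z_j}\Phi\big|_{\lambda Z+(1-\lambda)\tilde Z}\,d\lambda-\partial_{Z_j}\Phi(e_d,0,0,0).$$
For $i\le(j-2)_+$, the quantity $z^i\nabla^ia_j$ is an average of polynomials of degree at most $4-j+i$ that vanish at $(e_d,0,0,0)$.

Now assume (4.16) for both solutions. On a small chart and for small times, $|Z_1-e_d|$ is as small as we wish. For $2\le j\le4$,
$$|Z_j|\lesssim\rho_*^\alpha(z/\rho_*)^{j-1}\lesssim z^\alpha+\big(zt^{\alpha/4-1}\big)^{(j-1)/4},$$
because $z/\rho_*=\max\{1,(z/t)^{1/4}\}$ and $\rho_*\le\min\{z,t^{1/4}\}$.

Young's inequality now gives the coefficient bounds of Lemma 3.2, with $\Lambda=Ct^{\alpha/4-1}$. The functions $z^j\nabla^jv$ are bounded locally in $t>0$, which gives the required integrability.

## Appendix B. Proofs of auxiliary results

*Proof of Lemma 4.2.* Fix a smooth non-decreasing function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. For almost every $t$, the function $g(t)$ is continuous and $X_0(t)\in L^1_{\rm loc}$.

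(i) Integrate $\nabla\cdot(\chi(g/\delta)Y)$ and let $\delta\to0$.

(ii) Put $b:=\varphi\frac ag\gamma^\nu$ and $b_\delta:=b\,\chi(g/\delta)$. Integrate the identity
$$\nabla\cdot(b_\delta gM\sigma)=b_\delta|M|^2+b_\delta(J+2Ms)\cdot\sigma+g\nabla b_\delta\cdot M\sigma.$$
We have $g|\nabla b_\delta|\lesssim b|s|+b_\delta\gamma$. Absorb the term $b_\delta\gamma|M||\sigma|$ by Young's inequality, and let $\delta\to0$.

(iii) Locally $h\in L^4L^\infty$, so $hu\in L^{4/3}L^2$ and $\nabla h=\frac32g^{1/2}s\in L^4L^6$. Let $\Gamma'$ have compact support in $(0,\infty)$. Mollify the equation in $x$, apply the classical chain rule, and pass to the limit using these two bounds. For $\Gamma(h)=h^{5/3}$, truncate $\Gamma'$ and use that $g^{5/2}|u|+g^{3/2}|s||u|\in L^1_{\rm loc}$.

(iv) Put $a_\delta:=a\,\chi(g/\delta)^2(1-\chi(\delta g))^2$. Then $a_\delta|s|^2=|\nabla f|^2$, where $f=\Gamma(h)$ and $\Gamma'\in C_c^\infty((0,\infty))$.

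Locally $\nabla f\in L^6$ and $\nabla\Delta f\in L^2$. Hence $f\in L^2H^3$, and $\nabla^2f\in L^3$ by the Gagliardo–Nirenberg inequality. By (iii), $\partial_tf=-\nabla\cdot F_1+F_2$ with $F_1\in L^2$ and $F_2\in L^{3/2}$. For spatial mollifications of $f,F_1,F_2$ we have
$$\frac d{dt}\frac12\int\varphi|\nabla f|^2=\frac12\int\partial_t\varphi|\nabla f|^2-\int F_1\cdot\nabla\nabla\cdot(\varphi\nabla f)-\int F_2\,\nabla\cdot(\varphi\nabla f).$$
The right-hand side converges in $L^1_t$ as the mollification is removed. Applied to differences, the same formula shows that the mollifications converge in $C_tH^1_{\rm loc}$, up to time $t_0$. This proves (4.5) for $a_\delta$.

As $\delta\to0$, the terms at fixed times converge monotonically. The space-time integrands are dominated by
$$C\frac ag\big(1+g^6+X_0+g^2|M|^2\big),$$
which is locally integrable by the hypothesis and (ii). Dominated convergence gives (4.5). ∎

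## References

1. E. Beretta, M. Bertsch, R. Dal Passo, *Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation*, Arch. Ration. Mech. Anal. 129 (1995).
2. F. Bernis, *Finite speed of propagation for thin viscous flows when $2\le n<3$*, C. R. Acad. Sci. Paris 322 (1996).
3. F. Bernis, A. Friedman, *Higher order nonlinear degenerate parabolic equations*, J. Differential Equations 83 (1990).
4. A. L. Bertozzi, M. Pugh, *The lubrication approximation for thin viscous films: regularity and long-time behavior of weak solutions*, Comm. Pure Appl. Math. 49 (1996).
5. M. Chugunova, R. M. Taranets, *New dissipated energy for the unstable thin film equation*, arXiv:1002.3741.
6. F. Cornalba, J. Fischer, E. Maringová Kokavcová, *Hölder continuity of weak solutions to the thin-film equation in $d=2$*, preprint.
7. R. Dal Passo, H. Garcke, G. Grün, *On a fourth-order degenerate parabolic equation: global entropy estimates, existence, and qualitative behavior of solutions*, SIAM J. Math. Anal. 29 (1998).
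8. P. Daskalopoulos, R. Hamilton, *Regularity of the free boundary for the porous medium equation*, J. Amer. Math. Soc. 11 (1998).
9. N. De Nitti, J. Fischer, *Sharp criteria for the waiting time phenomenon in solutions to the thin-film equation*, arXiv:1907.05342.
10. S. P. Degtyarev, *Classical solvability of the multidimensional free boundary problem for the thin film equation in the case of partial wetting*, arXiv:1509.07974.
11. H. Dong, H. Zhang, *Schauder estimates for higher-order parabolic systems with time irregular coefficients*, Calc. Var. Partial Differential Equations 54 (2015).
12. L. C. Evans, *Quasiconvexity and partial regularity in the calculus of variations*, Arch. Ration. Mech. Anal. 95 (1986).
13. L. Giacomelli, M. V. Gnann, H. Knüpfer, F. Otto, *Well-posedness for the Navier-slip thin-film equation in the case of complete wetting*, J. Differential Equations 257 (2014).
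14. M. V. Gnann, *On the regularity for the Navier-slip thin-film equation in the perfect wetting regime*, arXiv:1508.00890.
15. M. V. Gnann, M. Petrache, *The Navier-slip thin-film equation for 3D fluid films: existence and uniqueness*, arXiv:1710.09903.
16. M. V. Gnann, A. C. Wisse, *Classical solutions to the thin-film equation with general mobility in the perfect-wetting regime*, arXiv:2310.20400.
17. G. Grün, *On Bernis' interpolation inequalities in multiple space dimensions*, Z. Anal. Anwend. 20 (2001).
18. G. Grün, *Droplet spreading under weak slippage: the optimal asymptotic propagation rate in the multi-dimensional case*, Interfaces Free Bound. 4 (2002).
19. G. Grün, *Droplet spreading under weak slippage: existence for the Cauchy problem*, Comm. Partial Differential Equations 29 (2004).
20. D. John, *On uniqueness of weak solutions for the thin-film equation*, arXiv:1310.6222.
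21. A. Jüngel, D. Matthes, *An algorithmic construction of entropies in higher-order nonlinear PDEs*, Nonlinearity 19 (2006).
22. C. Kienzler, H. Koch, J. L. Vázquez, *Flatness implies smoothness for solutions of the porous medium equation*, arXiv:1609.09048.
23. H. Koch, *Non-Euclidean singular integrals and the porous medium equation*, Habilitation thesis, Heidelberg, 1999.
24. R. S. Laugesen, *New dissipated energies for the thin fluid film equation*, Commun. Pure Appl. Anal. 4 (2005).
25. C. Seis, *The thin film equation close to self-similarity*, arXiv:1709.01306.
26. J. Simon, *Compact sets in the space $L^p(0,T;B)$*, Ann. Mat. Pura Appl. 146 (1987).
27. R. Taranets, M. Chugunova, *Contact-point behaviour and uniqueness of weak solutions to the thin-film equation*, arXiv:2612.00506.
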